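\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}

\title{On the answer length in the parallel repetition theorem}
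\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Raz's parallel repetition theorem says that if a two-prover game has value
  bounded away from one and answers of length $\ell$, then its $n$-fold
  repetition has value at most $\exp(-\Omega(n/\ell))$. Feige and Verbitsky
  showed in 1996 that this exponent is optimal up to a factor of $\log\ell$.

  We close the gap by showing that Raz's exponent is optimal up to a constant
  factor. For every $\delta>0$ and every $n$ we construct a game with value at
  most $\delta$ and answers of length $O_\delta(n)$ whose $n$-fold repetition
  has value $\Omega_\delta(1)$.
\end{abstract}

\section{Introduction}

This paper is about the number of parallel repetitions that are needed to
reduce the error of a two-prover game. Such games were introduced in the study
of interactive proofs~\cite{BGKW88}, and their repetition has since become a
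basic tool in hardness of approximation.

In a \emph{game} $\cG$, a verifier draws a pair of questions $(x,y)$ from a
known distribution on a finite set, and sends $x$ to Alice and $y$ to Bob.
Without communicating, they return answers $a\in\mathcal{A}$ and
$b\in\mathcal{B}$, and they win if a known predicate of $(x,y,a,b)$ holds. The
\emph{value} $\val(\cG)$ is the largest winning probability of a strategy, and
the \emph{answer length} is $\ell:=\log_2(|\mathcal{A}||\mathcal{B}|)$. In the
repeated game $\cG^n$ the provers receive $n$ independent pairs of questions
at once and must win on all of them.

The parallel repetition theorem of Raz~\cite{Raz98}, in the form given by
Holenstein~\cite{Hol09}, states that
\begin{align}\label{eq:raz}
  \val(\cG)\le 1-\eps \quad\implies\quad
  \val(\cG^n)\le\exp\left(-\Omega\left(\eps^3 n/\ell\right)\right)\;.
\end{align}
Thus $O(\ell)$ repetitions always reduce the value from one constant to
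another. It is perhaps surprising that $\ell$ should appear in \eqref{eq:raz}
at all, but Feige and Verbitsky~\cite{FV02} constructed games for which
$\Omega(\ell/\log\ell)$ repetitions are necessary. As far as we know, no
better two-prover lower bound has been published; see \cite{HHR16} for a
discussion of the gap. We prove that the upper bound is the correct one.

\begin{theorem}\label{thm:main}
  For every $0<\delta\le 1/2$ there exist $C,\beta>0$ such that for every
  $n\ge1$ there is a game $\cG$ with answer length at most $Cn$ satisfying
  \begin{align*}
    \val(\cG)\le\delta\qquad\text{and}\qquad\val(\cG^n)\ge\beta\;.
  \end{align*}
\end{theorem}

The proof gives $C=\delta^{-O(1)}$ and $\beta=\exp(-\delta^{-O(1)})$, and we do
not expect these constants to be optimal. It uses two standard results on
product sets in groups. If one only wants the value to be bounded away from
one, which is already enough to show that $1/\ell$ cannot be improved in
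\eqref{eq:raz}, then the same construction has an elementary analysis with
explicit constants:

\begin{theorem}\label{thm:gap}
  For every $n\ge1$ there is a game $\cG$ with answer length at most $1500n$
  satisfying
  \begin{align*}
    \val(\cG)\le 1-10^{-5}\qquad\text{and}\qquad\val(\cG^n)\ge 3/8\;.
  \end{align*}
\end{theorem}

\subsection{Proof idea}

As in \cite{FV02}, the provers in the repeated game bet on one event that
involves all $n$ coordinates. Their answers in each coordinate describe the
other coordinates well enough for the verifier to check this event. In our
case every pair of questions determines a bit, its \emph{parity}, and the event
is that the number of odd coordinates is even. This has probability at least
$1/2$ for every $n$.

Two requirements are in conflict here. The parity of another coordinate must be
computable from labels of $O(1)$ bits on average. At the same time, provers in
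a single game, who are free to invent the other $n-1$ coordinates, must not be
able to cancel their real parity. In particular, they must not be able to copy
their real questions into an invented coordinate.

To achieve both, we give every coordinate a random \emph{tag}
$\tau\in\{0,1\}^L$ with $L=O(\log n)$. With each position $m$ and bit $b$ we
associate a finite group whose elements take $O(m)$ bits to write down. The
questions with tag $\tau$ have one component in the group of $(m,\tau_m)$ for
every $m$, and the parity can be computed from any single component. When
coordinate $j$ is described to the verifier of coordinate $i$, the provers use
the component at the first position where the two tags differ. This position
has expectation at most two. Moreover, the group that is used does not occur in
the questions of coordinate $i$.

To bound the value of a single game, we show that a good strategy gives an
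approximate parity-preserving homomorphism from the group of the real questions
to the product of all groups used in the answers. The quality of the
approximation depends neither on $n$ nor on the sizes of the groups. We choose
the groups to be non-split extensions of $\SL_2(\F_p)$ for different primes
$p$, for which no such homomorphism exists.

\subsection{Decay rates}

The results can also be stated in terms of the asymptotic behavior of a fixed
game. Since $\val(\cG^{n+n'})\ge\val(\cG^n)\val(\cG^{n'})$, the \emph{decay
rate}
\begin{align*}
  \kappa(\cG):=\lim_{n\to\infty}\frac1n\log_2\frac{1}{\val(\cG^n)}
  =\inf_{n\ge1}\frac1n\log_2\frac{1}{\val(\cG^n)}
\end{align*}
is well defined. Let $\kappa(v,\ell)$ be the infimum of $\kappa(\cG)$ over games
with value at most $v$ and answer length at most $\ell$.

\begin{corollary}\label{cor:rate}
  For every fixed $0<v<1$ we have $\kappa(v,\ell)=\Theta(1/\ell)$ as
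  $\ell\to\infty$. Furthermore, $\kappa(1-\eps,\ell)=O(\eps/\ell)$ uniformly for
  $0<\eps\le10^{-5}$ and $\ell\ge1500$.
\end{corollary}

\begin{proof}
  The lower bound is \eqref{eq:raz}. For the upper bound, apply
  Theorem~\ref{thm:main} with $\delta=\min(v,1/2)$ and
  $n=\lfloor\ell/C\rfloor$.

  For the second statement take the game from Theorem~\ref{thm:gap} with
  $n=\lfloor\ell/1500\rfloor$. Let the verifier play it with probability
  $\lambda:=10^5\eps$, and otherwise send both provers a blank question and
  accept. The new game has value at most $1-\eps$. In its $N$-fold repetition
  the provers split the $Z$ non-blank coordinates into blocks of size at most
  $n$. By Jensen's inequality they win with probability at least
  $\E[(3/8)^{\lceil Z/n\rceil}]\ge(3/8)^{1+\lambda N/n}$.
\end{proof}

Raz's odd cycle example~\cite{Raz11} gives $\kappa(1-\eps,\ell)=O(\eps^2)$ for
$\ell\ge2$. We do not know if the two effects can be multiplied, and we leave
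open the joint dependence on the two parameters:

\begin{question}
  Is it true that $\kappa(1-\eps,\ell)=O(\eps^2/\ell)$, uniformly for small
  $\eps$ and large $\ell$?
\end{question}

\subsection{Related works}

Early examples showed that repetition need not decrease the value at all. One
of them is Feige's game with $\val(\cG^2)=\val(\cG)=1/2$~\cite{Fei91}. The games
of Feige and Verbitsky~\cite{FV02} keep a constant value for $n$ repetitions
using answers of length $O(n\log n)$. Braverman and Garg~\cite{BG15} proved a
parallel repetition theorem for games whose value tends to zero, and adapted
the example from \cite{FV02} to show that it is tight in that regime. For
projection games the answer length plays no role, as shown by
Rao~\cite{Rao11} and by Dinur and Steurer~\cite{DS14}.

Hązła, Holenstein and Rao~\cite{HHR16} narrowed the gap by allowing more
provers. Using sets without combinatorial lines, they obtained games with decay
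rate $O((\log\ell)^{\eta}/\ell)$ for any $\eta>0$, where the number of provers
grows as $\eta$ decreases. More recently, exponential decay has been
established for all multiplayer games (see \cite{Exp26}) and for two entangled
provers (see \cite{OAI26}). Our results concern only the classical value.

Several parts of our argument have precedents. Encoding a tag by its pairs
(position, bit) is a device from non-malleable cryptography due to Dolev, Dwork
and Naor~\cite{DDN00}. Our questions are tuples of group elements taken up to
translation, as in Milnor's construction of classifying spaces~\cite{Mil56},
and Lemma~\ref{lem:box} is a random filling argument in the spirit of
Gromov~\cite{Gro10}. Lemma~\ref{lem:blr} is a version of the homomorphism
test~\cite{BLR93,BCLR08}. Braverman, Khot and Minzer~\cite{BKM23} used the
Balog--Szemerédi--Gowers theorem to rule out approximate lifts from
$\mathbb{Z}_2^n$ to $\mathbb{Z}_4^n$ in their work on the GHZ game, and
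Theorem~\ref{thm:nolift} is a non-abelian statement of the same kind. In its
proof we pass to elements that centralize all defects of an approximate
homomorphism, an idea that appears in the work of Fujiwara and
Kapovich~\cite{FK16}.

\paragraph{Organization of the paper}
Section~\ref{sec:prelim} defines the groups and states the results we quote.
Section~\ref{sec:games} contains the construction and the part of the analysis
common to both theorems. Theorem~\ref{thm:gap} is proved in
Section~\ref{sec:gap} and Theorem~\ref{thm:main} in Section~\ref{sec:main}.
These last two sections can be read independently of each other.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two and $[n]:=\{1,\ldots,n\}$. All groups are finite. We
write $[a,b]:=aba^{-1}b^{-1}$. For a subset $S$ of a group, $S^t$ is the set of
products of $t$ elements of $S$, while for a group $G$ we write $G^t$ for the
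direct power. Strategies are deterministic, which does not affect the value.

Let $V$ be a vector space over $\F_2$. A group is \emph{graded by $V$} if it
comes with a homomorphism to $V$, which we always denote by $\chi$. A
homomorphism between two such groups is \emph{graded} if it preserves $\chi$.

\begin{definition}\label{def:groups}
  For a prime $p\ge7$ and a matrix $g$ over $\F_{p^2}$, let $\bar g$ be obtained
  by raising all entries of $g$ to the power $p$. We let
  \begin{align*}
    G_p:=\left\{g\in\SL_2(\F_{p^2}):\bar g=\pm g\right\}\;,
  \end{align*}
  graded by $\F_2$ through $\bar g=(-1)^{\chi(g)}g$. For a finite non-empty set
  $P$ of primes, all at least $7$, we let $G_P$ be the subgroup of
  $\prod_{p\in P}G_p$ consisting of tuples whose entries all have the same value
  of $\chi$. It is graded by this common value.
\end{definition}

The kernel of $\chi$ on $G_p$ is $\SL_2(\F_p)$. If $\theta\in\F_{p^2}$ is a
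square root of a non-residue of $\F_p$, then
$\chi(\diag(\theta,\theta^{-1}))=1$. Hence $\chi$ is onto and
$|G_p|=2p(p^2-1)$. Likewise, $\chi$ maps $G_P$ onto $\F_2$ with kernel
$\prod_{p\in P}\SL_2(\F_p)$, and for $p\in P$ the projection $G_P\to G_p$ is a
graded homomorphism.

\begin{lemma}\label{lem:groups}
  Let $p,q\ge7$ be distinct primes.
  \begin{enumerate}
  \item Every element of $\SL_2(\F_p)$ is a product of four commutators.
  \item Every homomorphism from $\SL_2(\F_p)$ to $\PSL_2(\F_{q^2})$ or to
    $\SL_2(\F_{q^2})$ is trivial.
  \item If $g\in G_q$ and $g^2=I$, then $\chi(g)=0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $U(t):=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and let
  $U'(t)$ be its transpose. A matrix
  $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\F_p)$ with
  $c\ne0$ equals $U(\frac{a-1}{c})U'(c)U(\frac{d-1}{c})$. If $c=0$, then left
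  multiplication by $U'(1)$ makes the lower left entry non-zero. So every
  element is a product of four matrices of the form $U(t)$ or $U'(t)$. In
  particular, $U(1)$ and $U'(1)$ generate the group. For $h:=\diag(2,1/2)$ we
  have
  \begin{align}\label{eq:conj}
    hU(t)h^{-1}=U(4t)\;,\qquad h^{-1}U'(t)h=U'(4t)\;.
  \end{align}
  Therefore $U(3t)$ and $U'(3t)$ are commutators, which proves Point~1.

  For Point~2, consider a homomorphism to $\PSL_2(\F_{q^2})$. Since $U(1)$ has
  odd order $p$, its image is represented by a matrix $g$ with $g^p=I$. By
  \eqref{eq:conj}, $g^4$ is conjugate to $g$ or to $-g$, and the latter is
  impossible because $(-g)^p=-I$. As $p\ne q$, the matrix $g$ is diagonalizable
  over the algebraic closure, with eigenvalues $\lambda,\lambda^{-1}$ where
  $\lambda^p=1$. Now $\lambda^4\in\{\lambda,\lambda^{-1}\}$ gives
  $\lambda^{15}=1$, hence $\lambda=1$ and $g=I$. The same applies to $U'(1)$, so
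  the homomorphism is trivial. It follows that a homomorphism to
  $\SL_2(\F_{q^2})$ has its image in $\{\pm I\}$. It is then trivial too, since
  the two generators have odd order.

  Finally, if $g^2=I$, then $g$ is diagonalizable with eigenvalues in
  $\{1,-1\}$. Its determinant is one, so $g=\pm I$ and $\bar g=g$.
\end{proof}

The next two results are needed only in Section~\ref{sec:main}. The first is a
form of Tao's non-commutative Balog--Szemerédi--Gowers theorem.

\begin{theorem}[{\cite[Theorem~5.4]{Tao08}}]\label{thm:bsg}
  For every $0<\zeta\le1/2$ there is an integer $2\le M\le\zeta^{-O(1)}$ with
  the following property. Let $X,Y,Z$ be subsets of a group, each of size at
  most $s$, such that $xy\in Z$ for at least $\zeta s^2$ pairs
  $(x,y)\in X\times Y$. Then there are a set $H=H^{-1}$ and an element $z$ such
  that $|X\cap zH|\ge s/M$ and $|H^t|\le M^ts$ for all $t\ge1$.
\end{theorem}

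\begin{theorem}[\cite{Gow08,NP11}]\label{thm:gowers}
  If every non-trivial complex representation of a group $K$ has dimension at
  least $k$, and $B\subseteq K$ has size $|B|>|K|/k^{1/3}$, then $B^3=K$.
\end{theorem}

By a classical result of Frobenius, one can take $k=(p-1)/2$ for
$K=\SL_2(\F_p)$. For a direct product of such groups the same holds with the
smallest of the primes, because a non-trivial representation is non-trivial on
some factor.

\section{The Games}\label{sec:games}

\subsection{Labels and parities}

Let $\cT$ be the family of the ten three-element subsets of $[5]$. We will use
two of its properties: any two members of $\cT$ intersect, and any two elements
of $[5]$ are avoided by some member of $\cT$.

\begin{definition}
  Let $G$ be a group graded by $\F_2$. A \emph{left label} over $G$ is a tuple
  $x\in G^5$. A \emph{right label} is a pair $y=(T,z)$ with $T\in\cT$ and
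  $z\in G^T$. The labels $x$ and $y$ are \emph{consistent} if $x_tz_t^{-1}$ is
  the same for all $t\in T$. In that case we call this element their
  \emph{shift} $s(x,y)$, and we call $\omega(x,y):=\chi(s(x,y))$ their
  \emph{parity}.
\end{definition}

Applying a graded homomorphism to all entries of two consistent labels gives
consistent labels with the same parity. Shifts also satisfy the following
identity, which is all that we will use about the answers of cheating provers.

\begin{claim}\label{cl:square}
  If each of the left labels $x,x'$ is consistent with each of the right labels
  $y,y'$, then
  \begin{align*}
    s(x,y)\,s(x',y)^{-1}=s(x,y')\,s(x',y')^{-1}\;.
  \end{align*}
\end{claim}

\begin{proof}
  The triples of $y$ and $y'$ have a common element $t$, and both sides equal
  $x_t(x'_t)^{-1}$.
\end{proof}

For $h\in G$ and $g\in G^5$ we write $hg:=(hg_1,\ldots,hg_5)$. Given $g\in G^5$
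and $T\in\cT$, define the labels
\begin{align*}
  x(g):=g_1^{-1}g\;,\qquad
  y(g,T):=\left(T,\;(g_{\min T}^{-1}\,g_t)_{t\in T}\right)\;.
\end{align*}
Neither label changes when $g$ is replaced by $hg$, and $y(g,T)$ does not depend
on the entries of $g$ outside $T$. The two labels are consistent, with
\begin{align}\label{eq:parity}
  \omega\big(x(g),y(g,T)\big)=\chi(g_1)+\chi(g_{\min T})\;.
\end{align}

\subsection{The verifier and the repeated strategy}

The game $\cG=\cG(n,r,p_0)$ has integer parameters $n,r\ge1$ and $p_0\ge7$. Let
$L:=\lceil2\log n\rceil+2$. For $m\in[L]$ and $b\in\{0,1\}$, use Bertrand's
postulate to fix a prime
\begin{align*}
  2^{2m+b-2}p_0<p(m,b)\le2^{2m+b-1}p_0\;.
\end{align*}
These primes are distinct and larger than $p_0$, and
\begin{align}\label{eq:size}
  \log|G_{p(m,b)}|\le1+6m+3\log p_0\le6m\log p_0\;.
\end{align}
For a \emph{tag} $\tau\in\{0,1\}^L$ we let
\begin{align*}
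  P(\tau):=\{p(m,\tau_m):m\in[L]\}\;,\qquad
  G_\tau:=G_{P(\tau)}\;,\qquad
  q_\tau(m):=p(m,1-\tau_m)\;.
\end{align*}
Note that $q_\tau(m)\notin P(\tau)$ for all $m$.

\begin{definition}
  The game $\cG(n,r,p_0)$ is played as follows.

  \emph{Questions.} The verifier picks a uniform tag $\tau$. For each $k\in[r]$
  it picks independent uniform $g^{(k)}\in G_\tau^5$ and $T^{(k)}\in\cT$, and
  sets $x^{(k)}:=x(g^{(k)})$ and $y^{(k)}:=y(g^{(k)},T^{(k)})$. Alice receives
  $\tau$ and $\bx=(x^{(1)},\ldots,x^{(r)})$. Bob receives $\tau$ and
  $\by=(y^{(1)},\ldots,y^{(r)})$.

  \emph{Answers.} Alice returns \emph{levels} $m_1,\ldots,m_{n-1}\in[L]$ with sum
  at most $8n$ and, for each $j\in[n-1]$ and $k\in[r]$, a left label $a_j^{(k)}$
  over $G_{q_\tau(m_j)}$. Bob returns an answer of the same form with right
  labels $b_j^{(k)}$.

  \emph{Predicate.} The verifier accepts if the two sequences of levels are
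  equal, $a_j^{(k)}$ is consistent with $b_j^{(k)}$ for all $j$ and $k$, and
  \begin{align}\label{eq:check}
    \omega\big(x^{(k)},y^{(k)}\big)
    =\sum_{j=1}^{n-1}\omega\big(a_j^{(k)},b_j^{(k)}\big)
    \qquad\text{for all }k\in[r]\;.
  \end{align}
\end{definition}

To make the answer sets independent of the questions, we number the well-formed
answers for each tag, and let the verifier reject numbers that are out of range.

\begin{lemma}\label{lem:complete}
  The game $\cG=\cG(n,r,p_0)$ has answer length at most $500nr\log p_0$, and
  $\val(\cG^n)\ge\frac34\cdot2^{-r}$.
\end{lemma}

\begin{proof}
  There are at most $\binom{8n}{n-1}\le2^{8n}$ sequences of levels. Over $G_p$
  there are $|G_p|^5$ left labels and $10|G_p|^3\le|G_p|^5$ right labels. By
  \eqref{eq:size}, the logarithm of the number of well-formed answers of one
  prover is at most $8n+30r\log p_0\cdot8n\le250nr\log p_0$.

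  In the repeated game both provers know all tags $\tau^1,\ldots,\tau^n$. For
  the analysis, extend the tags to infinite uniformly random strings, and for
  $i\ne j$ let $m(i,j)$ be the first position where $\tau^i$ and $\tau^j$
  differ. The probability that some $m(i,j)$ exceeds $L$ is at most
  $\binom n22^{-L}\le1/8$. Given $\tau^i$, the variables $m(i,j)$ for $j\ne i$
  are independent with $\Pr[m(i,j)=t]=2^{-t}$, so $\E[(3/2)^{m(i,j)}]=3$. By
  Markov's inequality,
  \begin{align*}
    \Pr\Big[\sum_{j\ne i}m(i,j)>8n\Big]\le3^n(2/3)^{8n}\le8^{-n}\;.
  \end{align*}
  Since $n8^{-n}\le1/8$, with probability at least $3/4$ all $m(i,j)$ are at most
  $L$ and all $n$ sums are at most $8n$. This event depends only on the original
  tags. Assume that it holds.

  In coordinate $i$ the provers list the other coordinates $j$ in increasing
  order. For each $j$ they give the level $m=m(i,j)$, and the images of their
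  $r$ labels from coordinate $j$ under the projection
  \begin{align*}
    G_{\tau^j}\to G_{p(m,\tau^j_m)}=G_{q_{\tau^i}(m)}\;.
  \end{align*}
  These answers are well-formed, and the projections preserve consistency and
  parity. Consequently, \eqref{eq:check} is the same condition in all $n$
  coordinates: for each $k\in[r]$, the parities of the $k$-th pairs of labels in
  the $n$ coordinates must sum to zero.

  Given the tags, these $nr$ parities are independent. By \eqref{eq:parity}, each
  equals one with probability $\frac12\Pr[1\notin T]=\frac15$. So the condition
  holds with probability $\big((1+(3/5)^n)/2\big)^r\ge2^{-r}$.
\end{proof}

\subsection{From strategies to approximate homomorphisms}

We turn to a single copy of the game. Fix a strategy and a tag $\tau$. Call
$(\bx,\by)$ \emph{winning} if it can be asked together with $\tau$ and the
answers to it are accepted. Let
\begin{align*}
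  \Gamma_\tau:=\prod_{j=1}^{n-1}\prod_{m=1}^{L}G_{q_\tau(m)}\;,
\end{align*}
graded by the sum of the values of $\chi$ on all factors.

\begin{claim}\label{cl:strategy}
  There are functions $f_1,\ldots,f_r$ from winning pairs to $\Gamma_\tau$ such
  that
  \begin{align}\label{eq:f-parity}
    \chi\big(f_k(\bx,\by)\big)=\omega\big(x^{(k)},y^{(k)}\big)
  \end{align}
  and, whenever all pairs in $\{\bx,\bx'\}\times\{\by,\by'\}$ are winning,
  \begin{align}\label{eq:f-square}
    f_k(\bx,\by)f_k(\bx',\by)^{-1}=f_k(\bx,\by')f_k(\bx',\by')^{-1}\;.
  \end{align}
\end{claim}

\begin{proof}
  For each $j$, let $f_k(\bx,\by)$ have the entry $s(a_j^{(k)},b_j^{(k)})$ in the
  factor $(j,m_j)$. Let all its other entries be the identity. Then
  \eqref{eq:f-parity} is the same as \eqref{eq:check}. If the four pairs are
  winning, then the answers to $\bx,\bx',\by,\by'$ all have the same levels, and
  \eqref{eq:f-square} follows by applying Claim~\ref{cl:square} in each factor
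  $(j,m_j)$.
\end{proof}

In both proofs we will restrict these functions to obtain the first of the
following two objects, and then convert it into the second.

\begin{definition}
  Let $G$ and $\Gamma$ be graded by the same space $V$. A \emph{flat function of
  density $\alpha$} for $G$ and $\Gamma$ is a map $F:A\times\cT\to\Gamma$, where
  $A\subseteq G^5$ and $|A|\ge\alpha|G|^5$, such that for all $g,g'\in A$ and
  $T\in\cT$:
  \begin{enumerate}
  \item[(F1)] $hg\in A$ and $F(hg,T)=F(g,T)$ for every $h\in G$.
  \item[(F2)] $\chi(F(g,T))=\chi(g_1)+\chi(g_{\min T})$.
  \item[(F3)] If $g$ and $g'$ agree outside position $i$, then
    $F(g,T')F(g',T')^{-1}$ is the same for all $T'\in\cT$ with $i\notin T'$.
  \end{enumerate}
  A \emph{$\zeta$-lift} from $G$ to $\Gamma$ consists of maps
  $\phi_1,\phi_2,\phi_3:G\to\Gamma$ and an element $c\in V$ such that at least
  $\zeta|G|^2$ pairs $(a,b)\in G^2$ satisfy
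  \begin{align}\label{eq:lift}
    \phi_1(a)\phi_2(b)=\phi_3(ab)\qquad\text{and}\qquad
    \chi(\phi_1(a))=\chi(a)+c\;.
  \end{align}
\end{definition}

\begin{lemma}\label{lem:box}
  If there is a flat function of density $\alpha$ for $G$ and $\Gamma$, then
  there is an $\alpha^{243}$-lift from $G$ to $\Gamma$.
\end{lemma}

\begin{proof}
  A \emph{step in direction $i$} is a move from $g\in A$ to some $g'\in A$ that
  agrees with $g$ outside position $i$; we allow $g'=g$. Its \emph{weight} is the
  common value in (F3). By (F2), $\chi$ maps this weight to
  $\chi(g_1)+\chi(g'_1)$. The weight of a walk is the ordered product of the
  weights of its steps.

  Consider consecutive steps $g\to g'\to g''$ in directions $i$ and $j$. Both
  weights can be computed using one triple $T$ that avoids $i$ and $j$, so their
  product is $F(g,T)F(g'',T)^{-1}$. Hence two operations preserve the weight of a
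  walk. If $i=j$, we can merge the two steps into one. If $i\ne j$, we can make
  the two changes in the opposite order, provided that the new middle point lies
  in $A$.

  For $u,v\in G^5$, change the entries of $u$ into those of $v$ in the order
  $1,\ldots,5$. Let $\Pi(u,v)$ be the weight of this walk if its six points lie
  in $A$, and the identity otherwise. By (F1), $\Pi(hu,hv)=\Pi(u,v)$ for all
  $h\in G$.

  Call a triple $(u,v,w)$ of points of $G^5$ \emph{good} if $A$ contains the box
  $\prod_{i=1}^5\{u_i,v_i,w_i\}$. For a good triple, the walk from $u$ through
  $v$ to $w$ has directions $1,\ldots,5,1,\ldots,5$. By exchanging consecutive
  steps in different directions, which keeps us in the box, we can bring them to
  the order $1,1,2,2,\ldots,5,5$. Merging the pairs gives the walk from $u$ to
  $w$. Therefore, good triples satisfy
  \begin{align}\label{eq:cocycle}
    \Pi(u,v)\,\Pi(v,w)=\Pi(u,w)\qquad\text{and}\qquad
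    \chi(\Pi(u,v))=\chi(u_1)+\chi(v_1)\;.
  \end{align}

  A uniformly random triple is good with probability at least
  $\alpha^{3^5}=\alpha^{243}$. This is the usual count of boxes~\cite{Erd64}:
  start with one random point and replace its five entries, one at a time, by
  three independent copies. By Jensen's inequality, the probability that all
  resulting points lie in $A$ is each time at least the cube of the previous one.

  If $u,v,w\in G^5$ and $a,b\in G$ are independent and uniform, then the triple
  $(a^{-1}u,v,bw)$ is uniform. So we can fix $u,v,w$ for which this triple is
  good for at least $\alpha^{243}|G|^2$ pairs $(a,b)$. Set
  \begin{align*}
    \phi_1(a):=\Pi(a^{-1}u,v)\;,\qquad
    \phi_2(b):=\Pi(v,bw)\;,\qquad
    \phi_3(h):=\Pi(u,hw)\;,
  \end{align*}
  and $c:=\chi(u_1)+\chi(v_1)$. Since $\Pi(a^{-1}u,bw)=\Pi(u,abw)$, the
  identities \eqref{eq:cocycle} give \eqref{eq:lift} for all these pairs.
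\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

When $\zeta$ is close to one, a $\zeta$-lift can be corrected to a homomorphism.

\begin{lemma}\label{lem:blr}
  If there is a $\frac{9}{10}$-lift from $G$ to $\Gamma$, then there is a graded
  homomorphism $\rho:G\to\Gamma$.
\end{lemma}

\begin{proof}
  Fix $h\in G$. For at least $4/5$ of the pairs $(a,b)$, both $(ah,b)$ and
  $(a,hb)$ satisfy \eqref{eq:lift}. Fix $b$ such that this holds for at least
  $4/5$ of the elements $a$, and let $\rho(h):=\phi_2(hb)\phi_2(b)^{-1}$. For
  those $a$ we have $\phi_1(ah)\phi_2(b)=\phi_3(ahb)=\phi_1(a)\phi_2(hb)$, that is,
  \begin{align}\label{eq:rho}
    \phi_1(ah)=\phi_1(a)\rho(h)\;.
  \end{align}
  Applying $\chi$ to \eqref{eq:rho} for one of them gives
  $\chi(\rho(h))=\chi(h)$.

  Now let $h,h'\in G$. By the union bound there is an element $a$ such that
  \eqref{eq:rho} holds for each of the three pairs $(a,h)$, $(ah,h')$ and
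  $(a,hh')$. Then
  \begin{align*}
    \phi_1(a)\rho(hh')=\phi_1(ahh')=\phi_1(ah)\rho(h')
    =\phi_1(a)\rho(h)\rho(h')\;,
  \end{align*}
  so $\rho$ is a homomorphism.
\end{proof}

Let $\cG:=\cG(n,1,7)$. By Lemma~\ref{lem:complete}, its answer length is at most
$1500n$ and $\val(\cG^n)\ge3/8$. Suppose that $\val(\cG)>1-10^{-5}$. Fix a
strategy and a tag $\tau$ such that the winning probability conditioned on
$\tau$ exceeds $1-10^{-5}$.

Let $A$ be the set of $g\in G_\tau^5$ such that $(x(g),y(g,T))$ is winning for
all ten $T\in\cT$. It has density at least $1-10^{-4}$. For $g\in A$ let
$F(g,T):=f_1(x(g),y(g,T))$, with $f_1$ from Claim~\ref{cl:strategy}.
Property~(F1) holds because the questions do not change when $g$ is replaced by
$hg$. Property~(F2) follows from \eqref{eq:parity} and \eqref{eq:f-parity}. If
$g,g'\in A$ agree outside position $i$, then $y(g,T)=y(g',T)$ whenever
$i\notin T$, so (F3) follows from \eqref{eq:f-square}.

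Since $(1-10^{-4})^{243}>9/10$, Lemmas~\ref{lem:box} and~\ref{lem:blr} give a
graded homomorphism $\rho:G_\tau\to\Gamma_\tau$. Every factor of $\Gamma_\tau$
is a group $G_q$ with $q\notin P(\tau)$. By Lemma~\ref{lem:groups}.2, $\rho$ is
trivial on $\prod_{p\in P(\tau)}\SL_2(\F_p)$, which is the kernel of $\chi$. Take
$h\in G_\tau$ with $\chi(h)=1$. Then $\rho(h)^2=\rho(h^2)$ is the identity, so
$\chi(\rho(h))=0$ by Lemma~\ref{lem:groups}.3. This contradicts the fact that
$\rho$ is graded.
\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

To make the value small we have to exclude $\zeta$-lifts for small $\zeta$. This
becomes possible when the primes are large and there are many parities to be
preserved at once. If $G$ is graded by $\F_2$, we grade $G^d$ by $\F_2^d$
coordinatewise.

\begin{theorem}\label{thm:nolift}
  For every $0<\zeta\le1/2$ there is an integer $D\ge7$ with the following
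  property. Let $2^d>D$, and let $P$ be a finite non-empty set of primes larger
  than $D$. Let $\Gamma_0$ be a direct product of groups $G_q$ with $q\notin P$,
  graded by the sum of the values of $\chi$ on its factors. Then there is no
  $\zeta$-lift from $G_P^d$ to $\Gamma_0^d$.
\end{theorem}

The point is that $D$ depends neither on the size of $P$ nor on the number of
factors of $\Gamma_0$, both of which grow with $n$.

\subsection{Theorem~\ref{thm:nolift} implies Theorem~\ref{thm:main}}

Given $\delta$, let $\alpha:=\delta^{10}/2$ and $\zeta:=\alpha^{243}$. Take $D$
from Theorem~\ref{thm:nolift} and let $d:=\lfloor\log D\rfloor+1$. Choose $r$ so
large that $r$ independent trials with success probability $10^{-10}$ give at
least $d$ successes with probability at least $1-\alpha$. Let $\cG:=\cG(n,r,D)$.
As $r$ and $D$ depend only on $\delta$, Lemma~\ref{lem:complete} provides
$C:=500r\log D$ and $\beta:=\frac34\cdot2^{-r}$.

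Suppose that $\val(\cG)>\delta$. Fix a strategy and a tag $\tau$ such that the
winning probability conditioned on $\tau$ exceeds $\delta$. We sample one
question for Alice and ten questions for Bob. Pick independent uniform
$g^{(1)},\ldots,g^{(r)}\in G_\tau^5$ and independent uniformly random functions
$\Theta_1,\ldots,\Theta_r:\cT\to\cT$, and let
\begin{align*}
  \bx:=\big(x(g^{(k)})\big)_{k\in[r]}\;,\qquad
  \by_T:=\big(y(g^{(k)},\Theta_k(T))\big)_{k\in[r]}\quad\text{for }T\in\cT\;.
\end{align*}
Let $\mathcal{E}$ be the event that all ten pairs $(\bx,\by_T)$ are winning. Each
of them is distributed as in the game, and they are independent and identically
distributed given $g^{(1)},\ldots,g^{(r)}$. By Jensen's inequality,
$\Pr[\mathcal{E}]\ge\delta^{10}=2\alpha$.

Each $\Theta_k$ is the identity with probability $10^{-10}$. By the choice of
$r$, we can fix $\Theta_1,\ldots,\Theta_r$ so that at least $d$ of them are the
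identity and $\mathcal{E}$ has conditional probability at least $\alpha$. After
renumbering, assume that $\Theta_1,\ldots,\Theta_d$ are the identity. We also fix
$g^{(k)}$ for $k>d$, keeping the conditional probability of $\mathcal{E}$ at
least $\alpha$.

Let $G:=G_\tau^d$. We view the remaining variables $g^{(1)},\ldots,g^{(d)}$ as a
single point $g\in G^5$, with entries $g_i=(g_i^{(1)},\ldots,g_i^{(d)})$. The
questions are now functions $\bx(g)$ and $\by_T(g)$. Let $A\subseteq G^5$ be the
set of points at which $\mathcal{E}$ holds, and for $g\in A$ let
\begin{align*}
  F(g,T):=\big(f_k(\bx(g),\by_T(g))\big)_{k\in[d]}\in\Gamma_\tau^d\;,
\end{align*}
with $f_k$ from Claim~\ref{cl:strategy}. Replacing $g$ by $hg$ for $h\in G$ does
not change any question, which gives (F1). Since $\Theta_k(T)=T$ for $k\le d$,
(F2) follows from \eqref{eq:parity} and \eqref{eq:f-parity}. For the same reason
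$\by_T(g)$ does not depend on $g_i$ for $i\notin T$, so (F3) follows from
\eqref{eq:f-square}.

Thus $F$ is a flat function of density $\alpha$. By Lemma~\ref{lem:box} there is
a $\zeta$-lift from $G_\tau^d$ to $\Gamma_\tau^d$, contrary to
Theorem~\ref{thm:nolift}.
\qed

\subsection{Proof of Theorem~\ref{thm:nolift}}

Take $M=M(\zeta)$ from Theorem~\ref{thm:bsg} and set
\begin{align*}
  R:=M^{106}\;,\qquad D:=2\left(MR^{R+1}\right)^3\;.
\end{align*}
Write $G:=G_P^d$ and $\Gamma:=\Gamma_0^d$. Let $K$ be the kernel of $\chi$ on $G$.
It is a direct product of groups $\SL_2(\F_p)$ with $p\in P$, and $|G|=2^d|K|$.
Let $\pi$ and $\pi'$ be the projections of $G\times\Gamma$ to $G$ and to $\Gamma$.

Suppose that $\phi_1,\phi_2,\phi_3,c$ form a $\zeta$-lift. Let
$Y,Z\subseteq G\times\Gamma$ be the graphs of $\phi_2$ and $\phi_3$, and let
\begin{align*}
  X:=\left\{(a,\phi_1(a)):\chi(\phi_1(a))=\chi(a)+c\right\}\;.
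\end{align*}
Theorem~\ref{thm:bsg} applies with $s=|G|$ and gives $H$ and $z$. Pick
$x_0\in X\cap zH$ and define
\begin{align*}
  S:=x_0^{-1}(X\cap zH)\;,\qquad
  \Sigma:=S^{-1}S\;,\qquad
  N:=\Sigma^{52}\cap\ker\pi\;.
\end{align*}
Then $1\in S\subseteq\Sigma=\Sigma^{-1}\subseteq H^2$. The map $\pi$ is injective
on $S$, and $|S|\ge|G|/M$. The set $S$, and hence every power of $\Sigma$, lies
in the subgroup $\{(g,\gamma):\chi(g)=\chi(\gamma)\}$. On this subgroup we write
$\chi$ for the common value. Finally, injectivity of $\pi$ on $S$ gives
$|S||N|=|SN|\le|H^{105}|\le M^{105}|G|$, so
\begin{align}\label{eq:kernel}
  |N|\le R\;.
\end{align}

We now imitate the last paragraph of Section~\ref{sec:gap}. The first claim
replaces the statement that $\rho$ is trivial on the kernel of $\chi$.

\begin{claim}\label{cl:kernel}
  $K\times\{1\}\subseteq\Sigma^{48}$.
\end{claim}

\begin{proof}
  Let $N_0:=\Sigma^9\cap\ker\pi$. For $x\in S$, the conjugation
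  $e\mapsto xex^{-1}$ maps $N_0$ into $N$. By \eqref{eq:kernel} there are at most
  $R^R$ maps from $N_0$ to $N$. Hence there is a subset $S'\subseteq S$ on which
  both this map and $\chi$ are constant, with
  \begin{align*}
    |S'|\ge\frac{|S|}{2^dR^R}\ge\frac{|K|}{MR^R}\;.
  \end{align*}
  Let $B:=S'^{-1}S'\subseteq\Sigma$. Every element of $B$ commutes with every
  element of $N_0$. Moreover, $\pi(B)\subseteq K$ and $|\pi(B)|\ge|S'|$. All
  $p\in P$ satisfy $(p-1)/2>(MR^R)^3$, so Theorem~\ref{thm:gowers} gives
  $\pi(B^3)=K$.

  For each $a\in K$ choose $\sigma(a)\in B^3$ with $\pi(\sigma(a))=a$. The
  \emph{defects} $\sigma(ab)^{-1}\sigma(a)\sigma(b)$ lie in
  $B^9\cap\ker\pi\subseteq N_0$, and therefore commute with all values of
  $\sigma$.

  Consider one factor $G_q$ of $\Gamma$, and let $\psi(a)\in G_q$ be the entry of
  $\sigma(a)$ in this factor. We show that the values of $\psi$ commute with each
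  other. If some defect has an entry $e\ne\pm I$ in this factor, then all values
  of $\psi$ commute with $e$. The matrices that commute with a non-scalar
  $2\times2$ matrix are polynomials in it, so they commute with each other. In
  the remaining case all defects have entries $\pm I$, and $\psi$ induces a
  homomorphism $K\to\PSL_2(\F_{q^2})$. It is trivial by
  Lemma~\ref{lem:groups}.2, so all values of $\psi$ are $\pm I$.

  Since this holds in every factor of $\Gamma$, for all $a,b\in K$ we have
  \begin{align*}
    ([a,b],1)=[\sigma(a),\sigma(b)]\in\Sigma^{12}\;.
  \end{align*}
  By Lemma~\ref{lem:groups}.1, applied in each factor of $K$, every element of
  $K$ is a product of four commutators. The claim follows.
\end{proof}

Let $x\in\Sigma^4$ have $\chi(x)=0$. Multiplying $x$ by
$(\pi(x)^{-1},1)\in\Sigma^{48}$ shows that $(1,\pi'(x))\in N$. Squares and
commutators have $\chi=0$, so
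\begin{align}\label{eq:few}
  \pi'(y^2)\in\pi'(N)\quad\text{and}\quad\pi'([x,y])\in\pi'(N)
  \qquad\text{for all }x,y\in\Sigma\;.
\end{align}

\begin{claim}\label{cl:commuting}
  There are $y_1,\ldots,y_{R+1}\in\Sigma$ with distinct values of $\chi$ such
  that $\pi'(y_1),\ldots,\pi'(y_{R+1})$ commute with each other.
\end{claim}

\begin{proof}
  Suppose that $y_1,\ldots,y_t$ have been chosen, where $0\le t\le R$. Partition
  the elements $x\in S$ according to the tuple $(\pi'([x,y_i]))_{i\le t}$. By
  \eqref{eq:kernel} and \eqref{eq:few} there are at most $R^R$ classes. Since
  $\pi$ is injective on $S$, the map $\chi$ takes at least
  $|S|/|K|\ge2^d/M>R^{R+1}$ values on $S$. So it takes more than $R$ values on
  some class.

  Fix $x$ in this class, and choose $x'$ in the same class such that
  $\chi(x^{-1}x')$ differs from $\chi(y_1),\ldots,\chi(y_t)$. For $i\le t$ we have
  $\pi'(xy_ix^{-1})=\pi'(x'y_ix'^{-1})$, which means that $\pi'(x^{-1}x')$ commutes
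  with $\pi'(y_i)$. We take $y_{t+1}:=x^{-1}x'\in\Sigma$.
\end{proof}

By \eqref{eq:kernel} and \eqref{eq:few}, there are $i\ne j$ with
$\pi'(y_i)^2=\pi'(y_j)^2$. As $\pi'(y_i)$ and $\pi'(y_j)$ commute, the element
$\gamma:=\pi'(y_i^{-1}y_j)$ satisfies $\gamma^2=1$. Applying
Lemma~\ref{lem:groups}.3 in every factor of $\Gamma$ gives $\chi(\gamma)=0$. But
$\chi(\gamma)=\chi(y_i)+\chi(y_j)\ne0$ by Claim~\ref{cl:commuting}, a
contradiction.
\qed

\begin{remark}
  Since $M=\zeta^{-O(1)}$, we have $\log D=\zeta^{-O(1)}$. In the proof of
  Theorem~\ref{thm:main} one can take $r=O(d+\log(1/\delta))$ by the Chernoff
  bound. This gives the values of $C$ and $\beta$ stated in the introduction.
\end{remark}

\end{document}
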